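\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{cl}{Claim}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}{\medskip {\bf Proof.} }
\newcommand{\fin}{\hfill $\diamondsuit$\medskip}
\newcommand{\step}[1]{\medskip {\bf #1}}

\begin{document}

\title[Harmonic maps with free boundary in any dimension]{Sharp estimates and quantification for harmonic maps with free boundary in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the energy identity and the absence of necks for sequences of stationary harmonic maps with free boundary and bounded energy. The dimension is arbitrary, and so are the closed target and the supporting submanifold. The proof rests on an optimal logarithmic estimate for the derivatives at the regularity scale, which also gives a uniform $W^{2,1}$ bound up to the free boundary.
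\end{abstract}

\maketitle

Let $(M,g)$ be a smooth compact Riemannian manifold of dimension $m\ge2$, with possibly empty boundary. We fix closed smooth submanifolds $K\subset N\subset\R^d$. A map $u\in H^1(M,N)$ whose trace takes values in $K$ is \emph{weakly harmonic with free boundary} if
$$\int_M\langle\nabla u,\nabla\varphi\rangle_g\,dv_g=0$$
for every $\varphi\in L^\infty\cap H^1(M,\R^d)$ with $\varphi\in T_uN$ a.e. in $M$ and $\varphi\in T_uK$ a.e. on $\partial M$. It is \emph{stationary} if, in addition, its energy
$$E(u)=\int_M|\nabla u|_g^2\,dv_g$$
is critical under the flows of vector fields tangent to $\partial M$. The smooth solutions are the harmonic maps such that $\partial_\nu u\perp T_uK$ on $\partial M$, and they are all stationary.

A \emph{bubble} is a nonconstant smooth harmonic map $\omega$ into $N$, defined either on $\mathbb S^2$, or on the closed disc with free boundary on $K$. By conformal invariance we also regard it as a map on a plane or a closed half-plane $H$. It is a bubble of a sequence $(u_i)$ at $a\in M$ if, along a subsequence and in coordinates $(y,z)\in\R^{m-2}\times\R^2$ orthonormal at $a$, there are $a_i\to a$, $\lambda_i\to0$ and a finite set $F$ such that
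$$u_i\big(a_i+\lambda_i(y,z)\big)\to\omega(z)\quad\hbox{in }\mathcal C^\infty_{loc}\big(\R^{m-2}\times(H\setminus F)\big).$$
Our main result is the following.

\begin{theo}\label{t1}
Let $u_i:M\to N$ be stationary harmonic maps with free boundary on $K$ such that $E(u_i)\le\Lambda$. There are a map $u_\infty\in H^1(M,N)$, a closed $(m-2)$-rectifiable set $\Sigma$ of finite $\HH^{m-2}$-measure and a positive function $\Theta$ on $\Sigma$ such that, along a subsequence, $u_i\to u_\infty$ weakly in $H^1$ and in $\mathcal C^\infty_{loc}(M\setminus\Sigma)$, and
$$|\nabla u_i|_g^2\,dv_g\rightharpoonup|\nabla u_\infty|_g^2\,dv_g+\Theta\,\HH^{m-2}\llcorner\Sigma .$$
For $\HH^{m-2}$-almost every $a\in\Sigma$, there are bubbles $\omega^1,\dots,\omega^J$ of $(u_i)$ at $a$, with $J\le C(M,g,N,K,\Lambda)$, such that
\begin{itemize}
\item $\Theta(a)=E(\omega^1)+\dots+E(\omega^J)$,
\item $a$ is a Lebesgue point of $u_\infty$, and the union of $\{u_\infty(a)\}$ and of the images of $\omega^1,\dots,\omega^J$ is connected.
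\end{itemize}
\end{theo}

The bubbles are found at pairwise separated points or scales on one sequence of two-dimensional slices. The energies of these slices tend to $\Theta(a)$, and their images tend to the above union in the Hausdorff distance. As in the interior theory, the subsequence which produces the bubbles may depend on $a$.

\begin{cor}\label{c1}
If the $u_i$ are stationary harmonic maps into the unit ball $\mathbb B^{n+1}\subset\R^{n+1}$ with free boundary on $\mathbb S^n$, then $\Sigma\subset\partial M$ and $\Theta\in2\pi\mathbb N$ almost everywhere on $\Sigma$.
\end{cor}

For $m=2$, the quantification into the ball is due to Da Lio \cite{DaL} on the disc and to Laurain and Petrides \cite{LP} on any surface. Jost, Liu and Zhu \cite{JLZ} then proved the energy identity and the no-neck property on surfaces for general $(N,K)$, even for approximate harmonic maps.

For $m\ge3$ and away from the boundary, Lin \cite{Lin} proved that the defect measure is rectifiable. The energy identity was obtained by Lin and Rivi\`ere \cite{LR} for spheres and by Naber and Valtorta \cite{NV2} for every target. At a free boundary, Scheven \cite{Sch} established partial regularity, and defect measures and bubbles were studied for boundary Ginzburg--Landau approximations in \cite{MS,DHS}. To our knowledge, no energy identity was known at a free boundary for $m\ge3$, even for the ball.

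\medskip Theorem \ref{t1} comes from an a priori estimate. Following Cheeger and Naber \cite{CN}, we define the \emph{regularity scale}
$$\rho(x)=\sup\left\{r\le1:\ u\hbox{ is smooth and }|\nabla u|_g\le r^{-1}\hbox{ on }B_g(x,r)\right\},$$
with $\rho(x)=0$ if $x$ is singular. This function is $1$-Lipschitz.

\begin{theo}\label{t2}
Let $u$ be a stationary harmonic map with free boundary such that $E(u)\le\Lambda$, and let $q\ge1$ be an integer. There is $C=C(M,g,N,K,\Lambda,q)$ such that, for all $a\in M$ and $R,t\in(0,1]$,
\begin{equation}\label{log}
\int_{B_g(a,R)\cap\{\rho^q|\nabla^qu|>t\}}\frac{dv_g}{\rho^2}\le C\,R^{m-2}\log\frac2t .
\end{equation}
Consequently, for every $p>0$,
\begin{equation}\label{Lp}
\int_{B_g(a,R)}\big(\rho^q|\nabla^qu|\big)^p\,\frac{dv_g}{\rho^2}\le C_p\,R^{m-2},
\end{equation}
where the integrals are taken over the regular set. In particular $\int_M|\nabla^qu|^{2/q}\,dv_g\le C$, and $u\in W^{2,1}(M,\R^d)$ with a uniform bound.
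\end{theo}

Both the logarithm and the exponent $2/q$ are optimal. Take for $M$ the product of the disc with a flat torus, and $u=\frac{z-1+\lambda}{1-(1-\lambda)z}$, with values in $\mathbb B^2$. Then $\rho\simeq\lambda+|z-1|$ and $\rho^q|\nabla^qu|\simeq\lambda/\rho$. For $R=1$ and $a$ on $\{z=1\}$, the integral in \eqref{log} is of order $\log\frac1t$ when $\lambda\le t\ll1$. Moreover $\int|\nabla^qu|^p\to+\infty$ as $\lambda\to0$ if $p>2/q$.

The interior $W^{2,1}$ bound was conjectured by Lin and Rivi\`ere. It was recently proved on Euclidean domains by Dai, Wang and Wang \cite{DWW} and by Li \cite{Li}. Li goes through weighted decay estimates on annular regions, which are close in spirit to the flat interior case of \eqref{log}. Our proof is independent of these results and of \cite{NV2}, and uses neither annular regions nor a central submanifold. It is local, so that both theorems also apply on compact sets to the extensions of stationary $\frac12$-harmonic maps (see \cite{MS}).

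We study the Jones number $\beta$ of the energy measure. Either $\beta$ decays from one scale to the next, or the measure has some thickness around its best plane. In the second case the thickness persists, and it becomes visible after $O(\log\frac1\beta)$ further scales. The monotonicity formula bounds the number of times this can happen.

Several ingredients are borrowed. The control of Jones numbers by the monotonicity formula comes from \cite{NV1}. Harmonic blow-up of an excess goes back to De Giorgi and Allard \cite{All1}, and three-scale arguments to Simon \cite{Sim}. The favourable sign of the radial term in the stationarity identity is also exploited in \cite{NV2,DWW}, and a variance function appears in \cite{Li}. The slicing follows \cite{Lin,LR}.

\medskip Section \ref{s1} contains the proof of Theorem \ref{t2}. Its core is the blow-up analysis of Claim \ref{blow}, which leads to the alternative of Claim \ref{alt}. Theorem \ref{t1} and Corollary \ref{c1} are proved in Section \ref{s2}.

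\section{Regularity results}\label{s1}

We assume $m\ge3$, since the case $m=2$ follows by taking the product with a circle. We set $k=m-2$ and denote by $B_r(x)$, $B^k_r(y)$ and $\mathbb D_r$ the Euclidean balls of $\R^m$, $\R^k$ and $\R^2$. In orthonormal coordinates $\xi=(y,z)\in\R^k\times\R^2$, we let $L_0=\R^k\times\{0\}$ and $Q_r=B_r^k\times\mathbb D_r$. All maps are stationary with free boundary and have energy at most $\Lambda$. Constants may depend on $M,g,N,K,\Lambda$.

We work in a chart in which $|g-\mathrm{Id}|\le10^{-2}$. Near $\partial M$ we use Fermi coordinates, so that $M=\{x_m\ge0\}$, $g_{mm}=1$ and $g_{bm}=0$ for $b<m$. We extend $u$, $g$ and $\rho$ by reflection in the domain only, across the \emph{mirror} $\{x_m=0\}$. The extended metric is Lipschitz. The extended map is still stationary, because the sum of a vector field and of its mirror image is tangent to $\partial M$. Smoothness is understood on each side of the mirror, up to the mirror. All centers stay in a compact part of the chart, and all radii are smaller than a small constant $r_0$. The function $\rho$ is $2$-Lipschitz in the coordinates we use.

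Let $\mu=|\nabla u|^2dx$ and $u^{x,r}(\xi)=u\big(x+r\,g(x)^{-1/2}\xi\big)$. For $w=u^{x,r}$, we define
$$\vartheta(x,r)=\int_{B_1}|\nabla w|^2,\qquad \tau(x,r)^2=\min_W\int_{B_1}|\nabla_Ww|^2,$$
$$\beta(x,r)^2=\min_L\int_{B_1}\dist(\xi,L)^2\,|\nabla w|^2\,d\xi .$$
Here $W$ is a linear $k$-plane, $\nabla_Ww$ is the restriction of $\nabla w$ to $W$, and $L$ is an affine $k$-plane. Note that $\beta(x,\sigma r)\le\sigma^{-m/2}\beta(x,r)$ for $\sigma\le1$.

We set $S_{bc}=\partial_bw\cdot\partial_cw$ and $T=|\nabla w|^2\,\mathrm{Id}-2S$. The rescaled metric equals $\mathrm{Id}$ at the origin and is $Cr$-Lipschitz. Stationarity therefore reads, for compactly supported vector fields $X$,
\begin{equation}\label{stat}
\int T:\nabla X=\int E_0\cdot X+E_1:\nabla X,\qquad |E_0|+|E_1|\le Cr(1+|\xi|)|\nabla w|^2 .
\end{equation}
Radial fields give the monotonicity formula $r\frac d{dr}\big(e^{Cr}\vartheta(x,r)\big)\ge\int_{\partial B_1}|\xi\cdot\nabla w|^2$. Hence, for $s\le r$,
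\begin{equation}\label{mono}
\vartheta(x,s)\le e^{Cr}\vartheta(x,r)\le C,\qquad\int_{B_{r_0}(x)}\frac{|(x'-x)\cdot\nabla u(x')|^2}{|x'-x|^m}\,dx'\le C .
\end{equation}
In particular $\mu(B_r(x))\le Cr^k$ and $\beta\le C$.

Let $\zeta$ be a cut-off function with $\nabla_z\zeta=0$ near $L_0$, and let $X=\zeta^2(0,z)$. Then
$$\big|T:\nabla X-2\zeta^2|\nabla_yw|^2\big|\le C|\zeta|\big(|z|^2|\nabla w|^2+|z||\nabla w||\nabla_yw|\big),$$
so that
\begin{equation}\label{cacc}
\int\zeta^2|\nabla_yw|^2\le C_\zeta\Big(\int_{\operatorname{supp}\zeta}|z|^2|\nabla w|^2+r\Big).
\end{equation}

We shall also need an elementary fact. Suppose that $f\ge0$ is bounded on $B_1$ and that $f(\xi)\le As^{-m}\int_{B_s(\xi)}f$ whenever $B_s(\xi)\subset B_1$. Then, for every affine $k$-plane $L$,
\begin{equation}\label{mean}
\sup_{B_{1/2}}f\le C(m,A)\,I,\qquad I=\int_{B_1}\dist(\cdot,L)^2f .
\end{equation}
Indeed, let $\mathcal M=\sup(1-|\xi|)^{m+2}f(\xi)$. Take $s=\frac{1-|\xi|}2$ and split $B_s(\xi)$ according to whether $\dist(\cdot,L)\ge\kappa s$. This gives $\mathcal M\le CA(\kappa^{-2}I+\kappa^2\mathcal M)$, and we choose $\kappa$ small.

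The only nonlinear regularity theorem we use is due to Bethuel \cite{Bet} in the interior and to Scheven \cite{Sch} at the boundary: \emph{there is $\eps>0$ such that $u$ is smooth near $x$, up to the boundary, as soon as $r^{-k}\int_{B_g(x,r)}|\nabla u|_g^2\,dv_g\le\eps$ for some $r\le r_0$.} We first put it in quantitative form.

\begin{cl}\label{reg}
There are $\eps_0>0$ and constants $C_q$ such that:
\begin{enumerate}[(a)]
\item if $r\le\rho(x)$, then $r^q|\nabla^qu(x)|\le C_q\min\big\{\vartheta(x,\frac r8)^{1/2},\beta(x,r)\big\}$;
\item if $\vartheta(x,r)\le\eps_0$, then $\rho(x)\ge\frac r4$.
\end{enumerate}
\end{cl}

\pf In (a), the gradient of $w=u^{x,r}$ is bounded on $B_{1/2}$. A ball of small fixed radius is thus sent into a chart of $N$. If the ball meets the mirror, we take Fermi coordinates relative to $K$. The boundary condition then becomes a homogeneous Neumann condition for the components tangent to $K$, and a homogeneous Dirichlet condition for the others. The equation is $\Delta_gw=\Gamma(w)(\nabla w,\nabla w)$, which we regard as linear in $\nabla w$ with bounded coefficients. The linear $L^p$ and Schauder estimates give the bound by $\vartheta(x,\frac r8)^{1/2}$. Used with $q=1$ at all points of $B_{1/4}$, this bound shows that $|\nabla w|^2$ satisfies the hypothesis of \eqref{mean} on $B_{1/4}$. Hence $\vartheta(x,\frac r8)\le C\beta(x,r)^2$.

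In (b), for $\eps_0$ small, $u$ is smooth on the closure of $B_g(x,\frac r2)$. Let $x_1$ maximize $\big(\frac r2-d_g(x,\cdot)\big)|\nabla u|_g$ there. If the maximum is at most $1$, we are done. Otherwise $s=(2|\nabla u|_g(x_1))^{-1}$ satisfies $s\le\rho(x_1)$. Then (a) and \eqref{mono} give $\frac12\le C\sqrt{\eps_0}$, which is false for small $\eps_0$.
\fin

By (b) and the standard density estimate for integrable functions, the singular set $\{\rho=0\}$ is $\HH^k$-negligible. Next we check that $\beta$ is small at most points and scales.

\begin{cl}\label{rare}
For every $\eps>0$ there is $C_\eps$ such that, for $R\le r_0/10$,
$$\sum_{j\ge0}\mu\big\{x\in B_{3R}(a):\ \beta(x,2^{-j}R)>\eps\big\}\le C_\eps R^k .$$
\end{cl}

\pf For $w=u^{x,r}$, let
$$P(x,r)=\int_{B_2}\int_{B_2}|(\xi-\xi')\cdot\nabla w(\xi)|^2\,|\nabla w(\xi')|^2\,d\xi\,d\xi' .$$
For $r\le R$, Fubini's theorem gives
$$\int_{B_{3R}(a)}P(x,r)\,d\mu(x)\le\frac C{r^m}\int_{B_{6R}(a)}\int_{B_{5r}(x')}|(x''-x')\cdot\nabla u(x'')|^2\,dx''\,d\mu(x').$$
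By \eqref{mono}, the sum over $r=2^{-j}R$ is at most $CR^k$. It is therefore enough to show that $\beta(x,r)\to0$ along any sequence of maps, points and radii for which $P(x,r)+r\to0$.

After extraction, $S\,d\xi$ converges on $B_2$ to a measure $\bar S$ with values in nonnegative matrices. Let $\bar\mu$ be its trace, which we may assume nonzero. The tensor $\bar\mu\,\mathrm{Id}-2\bar S$ is divergence free. Moreover $\int_{B_2}\bar S(d\xi)(\xi-\xi',\xi-\xi')=0$ for $\bar\mu$-almost every $\xi'$, hence for every $\xi'\in\operatorname{supp}\bar\mu$. Taking differences, we see that $\bar S$ vanishes on the direction $W$ of the affine hull of $\operatorname{supp}\bar\mu$.

If $\dim W=m$, then $\bar\mu=0$. If $\dim W=m-1$ and $e$ is a unit normal to $W$, then $\bar S=\bar\mu\,e\otimes e$, so that $\partial_e\bar\mu=0$. This is impossible for a nonzero measure carried by a hyperplane parallel to $W$. Thus $\bar\mu$ is carried by a $k$-plane, and $\beta\to0$.
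\fin

We now describe the situation where $\beta$ is small but the energy is not. Let $0<\theta\le10^{-2}$. Consider maps $u_i$, points $x_i$ and radii $r_i$ such that, all quantities being computed for $u_i$,
\begin{equation}\label{seq}
\beta_i:=\beta(x_i,r_i)\to0,\qquad r_i=o(\beta_i^2),\qquad\rho(x_i)<\tfrac14\theta r_i .
\end{equation}
Let $w_i$ be the map $u_i^{x_i,r_i}$, written in orthonormal coordinates $(y,z)$ in which $L_0$ realizes $\beta_i$ and $x_i$ becomes a point $(0,z_i)$. We set $\mu_i=|\nabla w_i|^2d\xi$.

\begin{cl}\label{blow}
After extraction, the following statements hold in $Q_{1/2}$.
\begin{enumerate}[(i)]
\item $\mu_i\rightharpoonup\Theta\,\HH^k\llcorner L_0$ for a constant $\Theta>0$, and $\rho/r_i\to0$ locally uniformly on $L_0$. On compact sets disjoint from $L_0$, $w_i$ is smooth for large $i$ and $\nabla w_i\to0$ uniformly.
\item There are harmonic maps $h:B^k_{1/2}\to\R^2$ and $v:Q_{1/2}\setminus L_0\to\R^d$, and a nonnegative function $V\in L^1_{loc}(B^k_{1/2})$, with the following property. If $\ell_i\to\ell$ are affine maps $\R^k\to\R^2$ and $L_i$ is the graph of $\beta_i\ell_i$, then
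\begin{equation}\label{second}
\beta_i^{-2}\dist(\cdot,L_i)^2\mu_i\rightharpoonup|z|^2|\nabla v|^2d\xi+\big(V+\Theta|h-\ell|^2\big)\HH^k\llcorner L_0 .
\end{equation}
\item If $V$ is constant on $B^k_{1/4}$, then, with $C_0$ depending only on $m$,
$$\limsup\beta_i^{-2}\beta(x_i,\theta r_i)^2\le C_0\big(\theta^2+\theta^{-2}V\big).$$
\item Let $\sigma\le\frac1{10}$, and let $x_i'$ be points whose coordinates tend to $(y',z')$, with $|y'|\le\frac13$ and $|z'|\le\frac\sigma3$. Then
$$\liminf\beta_i^{-2}\beta(x_i',\sigma r_i)^2\ge\sigma^{-m}\int_{B^k_{\sigma/2}(y')}V .$$
\end{enumerate}
\end{cl}

\pf

\step{Step 1: Proof of (i).}
Claim \ref{reg} gives $\vartheta(x_i,\theta r_i)>\eps_0$. As $\beta_i\to0$, this forces $\limsup|z_i|\le\theta$. So $Q_{1/2}$ lies in the ball on which $\beta_i$ is computed, and \eqref{cacc} gives
\begin{equation}\label{bounds}
\int_{Q_{1/2}}|z|^2d\mu_i\le\beta_i^2,\qquad\int_{Q_s}|\nabla_yw_i|^2\le C_s\beta_i^2\quad\hbox{for }s<\tfrac12 .
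\end{equation}
The limit of $\mu_i$ is nonzero and carried by $L_0$. It is invariant under translations along $L_0$, by \eqref{stat} with $X$ parallel to $L_0$. Hence it has the stated form. In particular no subsequence has bounded gradient near a point of $L_0$, so that $\rho/r_i\to0$ there. On compact sets disjoint from $L_0$ the energy is $O(\beta_i^2)$. By Claim \ref{reg}, all the derivatives of $w_i$ are $O(\beta_i)$ on such sets.

\step{Step 2: The map $v$.}
The set $Q_{1/2}\setminus L_0$ is connected. If $c_i$ is the value of $w_i$ at a base point of this set, $(w_i-c_i)/\beta_i$ therefore converges there locally uniformly to some map $\bar v$. Since $\Delta_gw_i=O(\beta_i^2)$, the map $\bar v$ is harmonic away from the limit $\Pi$ of the mirrors. If there is no such limit, or if it misses $Q_{1/2}$, we set $v=\bar v$.

Otherwise we take the base points on the mirrors, converging to a point of $\Pi\cap Q_{1/2}\setminus L_0$. Then $c_i\to c\in K$. Let $\pi$ be the orthogonal projection onto $T_cK$. On the mirror $w_i\in K$, so the component of $w_i-c_i$ normal to $T_{c_i}K$ is $O(|w_i-c_i|^2)=O(\beta_i^2)$. Moreover $\partial_\nu w_i\perp T_{w_i}K$. Thus $(1-\pi)\bar v=0$ and $\partial_\nu\pi\bar v=0$ on $\Pi\setminus L_0$, and $\bar v$ is even near each point of this set. We let $v=\pi\bar v\pm(1-\pi)\bar v$, with opposite signs on the two sides of $\Pi$. By Schwarz reflection, $v$ is harmonic in $Q_{1/2}\setminus L_0$.

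In both cases $\beta_i^{-2}S[w_i]\to S[v]$ in $L^1_{loc}(Q_{1/2}\setminus L_0)$. By \eqref{bounds},
\begin{equation}\label{vb}
\int_{Q_{1/2}}|z|^2|\nabla v|^2\le1,\qquad\nabla_yv\in L^2_{loc}(Q_{1/2}).
\end{equation}

Let $(s,\alpha)$ be the polar coordinates of $z$. We fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[3,+\infty)$, with $\chi'<0$ on $[1,2]$. We claim that
\begin{equation}\label{ang}
s^{-1}|\partial_\alpha v|\hbox{ is locally bounded in }Q_{1/2}.
\end{equation}
The map $\partial_\alpha v$ is in $L^2$, is harmonic away from $L_0$, and has zero mean on circles. Given $\zeta\in\mathcal C^\infty_c(Q_{1/2})$, let $\zeta'$ be $\zeta$ minus its mean on circles. Then $\zeta'$ is smooth and vanishes on $L_0$, so that $|\Delta(\chi(s/t)\zeta')|\le C/t$. Therefore
$$\Big|\int\partial_\alpha v\,\Delta\zeta\Big|=\Big|\int\partial_\alpha v\,\Delta\big(\chi(s/t)\zeta'\big)\Big|\le C\|\partial_\alpha v\|_{L^2(\{s\le3t\})}\to0\quad\hbox{as }t\to0 .$$
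So $\partial_\alpha v$ is harmonic across $L_0$. Having zero mean on circles, it vanishes on $L_0$. This proves \eqref{ang}.

\step{Step 3: The moments of $\mu_i$.}
By \eqref{bounds} and the Cauchy--Schwarz inequality, we may assume that
$$\beta_i^{-1}z\,\mu_i\rightharpoonup\Theta h\,\HH^k\llcorner L_0,\qquad\beta_i^{-2}|z|^2\mu_i\rightharpoonup|z|^2|\nabla v|^2d\xi+\eta ,$$
where $\Theta\int|h|^2\le1$ and $\eta$ is a nonnegative measure on $L_0$. Let $V=\eta-\Theta|h|^2dy$, which is for now a signed measure. Since $\dist(\cdot,L_i)=(1+o(1))|z-\beta_i\ell_i(y)|$, we get \eqref{second} by expanding the square.

For $f\in\mathcal C^\infty_c(Q_{1/2})$, we take $X=(-\nabla_yf,\nabla_zf)$ in \eqref{stat}. The mixed terms cancel by the symmetry of $T$. As $r_i=o(\beta_i^2)$, we obtain
\begin{equation}\label{wave}
\int\Delta_yf\,d\mu_i-2\int S[w_i]:\nabla_y^2f=\int T[w_i]:\nabla_z^2f+o(\beta_i^2).
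\end{equation}
Let $\phi\in\mathcal C^\infty_c(B^k_{1/2})$ and $f=\phi(y)\chi(8s)z_b$, where $z_b$ is a component of $z$. Then $\nabla_z^2f$ vanishes near $L_0$, so all the terms but the first are $O(\beta_i^2)$. Dividing by $\beta_i$ gives $\int h\,\Delta\phi=0$. Hence $h$ is harmonic.

\step{Step 4: A Pohozaev inequality.}
Let $\kappa(s)=-s\chi'(s)\ge0$. We claim that for every affine $\ell$ and every nonnegative $\phi\in\mathcal C_c^\infty(B^k_{1/2})$,
\begin{equation}\label{poh}
\limsup_{t\to0}\int\phi(y)\,\kappa(s/t)\,|\partial_sv|^2\le\frac12\int\Delta\phi\,\big(dV+\Theta|h-\ell|^2dy\big).
\end{equation}
It suffices to treat $\ell=0$. The general case is the same computation in orthonormal coordinates adapted to the graph of $\beta_i\ell$. These coordinates converge to $(y,z)$, the bounds \eqref{bounds} still hold up to a constant, and \eqref{second} gives the new value of $\eta$.

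For $t<\frac1{48}$, we use \eqref{wave} with
$$f=\phi(y)\psi(s),\qquad\psi(s)=\chi(8s)\int_0^ss'\chi(s'/t)\,ds' .$$
We have $\psi=s^2/2$ near $0$ and $|\psi|\le C\min(s^2,t^2)$. By \eqref{bounds}, the left-hand side of \eqref{wave} divided by $\beta_i^2$ tends, up to an error $O(t^2)$, to
$$\frac12\int\Delta\phi\,d\eta+\int\psi\,\Delta\phi\,|\nabla v|^2 .$$
The last integral tends to $0$ with $t$, by \eqref{vb} and dominated convergence. For the right-hand side we use the identity
$$T[w]:\nabla_z^2\psi=|\nabla_yw|^2\Delta_z\psi+\Big(\frac{\psi'}s-\psi''\Big)\Big(|\partial_sw|^2-\frac{|\partial_\alpha w|^2}{s^2}\Big).$$
Near $L_0$ it equals $2|\nabla_yw|^2\ge0$. By Fatou's lemma, the lower limit of the right-hand side of \eqref{wave} divided by $\beta_i^2$ is thus at least $\int\phi\,T[v]:\nabla_z^2\psi$.

We now let $t\to0$ in this integral. On $\{s\ge3t\}$, the Hessian of $\psi$ is $O(t^2)$ and is supported in $\{s\ge\frac1{16}\}$. On $\{s\le3t\}$, we have $|\Delta_z\psi|\le C$ and $\psi'/s-\psi''=\kappa(s/t)$. The tangential and angular terms tend to $0$ by \eqref{vb} and \eqref{ang}. Only the radial term remains, and \eqref{poh} follows.

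With $\ell=0$, \eqref{poh} shows that $\Delta\eta\ge0$. So $\eta$ is a subharmonic function, and $V\in L^1_{loc}$. By \eqref{second}, almost everywhere $V+\Theta|h-c|^2\ge0$ for all $c\in\mathbb Q^2$. Hence $V\ge0$, and (ii) is proved.

\step{Step 5: Proof of (iii).}
If $\phi$ is supported in $B^k_{1/4}$, the right-hand side of \eqref{poh} is now $\Theta\int\phi\,|\nabla h-\nabla\ell|^2$. Split $\phi$ by a fine partition of unity, and take on each piece a tangent map of $h$ for $\ell$. The sum of the right-hand sides is arbitrarily small, so the left-hand side of \eqref{poh} is zero. With \eqref{vb} and \eqref{ang}, we get for every $s_0<\frac14$ that
$$\int_{B^k_{s_0}\times\{t\le|z|\le2t\}}|\nabla v|^2\to0\quad\hbox{as }t\to0 .$$
It follows that $\nabla v\in L^1_{loc}(Q_{1/4})$. It also follows that $t^{-1}\int|\nabla v|\to0$ on the same shells. A cut-off argument then shows that $\nabla v$ is divergence free and curl free across $L_0$, hence harmonic in $Q_{1/4}$. By \eqref{mean} and \eqref{vb}, $|\nabla v|\le C(m)$ on $Q_{3\theta}$.

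Let $\ell$ be the tangent map of $h$ at $0$. Since $\sqrt\Theta\,h$ is harmonic with $L^2$ norm at most $1$, we have $\Theta|h-\ell|^2\le C(m)\theta^4$ on $B^k_{3\theta}$. We use the graph of $\beta_i\ell$ as a competitor on $B_\theta((0,z_i))\subset Q_{3\theta}$. By \eqref{second},
$$\limsup\beta_i^{-2}\beta(x_i,\theta r_i)^2\le C(m)\,\theta^{-m}\big(\theta^{m+2}+\theta^kV+\theta^{k+4}\big),$$
which is (iii).

\step{Step 6: Proof of (iv).}
Let $U=B_{3\sigma/5}((y',0))$. Since $g(x_i')-g(x_i)\to0$, there are $k$-planes $L_i$ such that
$$\beta(x_i',\sigma r_i)^2\ge(1-o(1))\,\sigma^{-m}\int_U\dist(\cdot,L_i)^2d\mu_i .$$
We may pass to a subsequence which realizes the lower limit, and assume that these quantities are $O(\beta_i^2)$. By the triangle inequality, the nonnegative quadratic polynomials $P_i(y)=\dist((y,0),L_i)^2$ satisfy $\int_UP_i\,d\mu_i=O(\beta_i^2)$. By (i), their coefficients are $O(\beta_i^2)$. So $L_i$ is the graph of $\beta_i\ell_i$ with $\ell_i$ bounded, and \eqref{second} gives (iv).
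\fin

Let $c_0=2^{-k}|B^k_1|$. From now on, $\theta\le10^{-2}$ is a fixed power of $\frac12$ such that $C_0\theta^2\le\frac18$ and $c_0\theta^{-2}>8C_0$. The next claim says that if the tilt $\tau$ is negligible, then $\beta$ keeps growing once it has started to grow.

\begin{cl}\label{three}
There is $\eps_1\in(0,1)$ such that, if
$$\beta(x,r)\le\eps_1,\quad\tau(x,r)\le\eps_1\beta(x,r),\quad r\le\eps_1\beta(x,r)^2,\quad\rho(x)<\tfrac14\theta^2r,$$
and $\beta(x,\theta r)\ge\beta(x,r)$, then $\beta(x,\theta^2r)\ge2\beta(x,\theta r)$.
\end{cl}

\pf Otherwise there is a sequence of counterexamples satisfying \eqref{seq} and $\tau(x_i,r_i)=o(\beta_i)$. We apply Claim \ref{blow}, and first show that $V$ is constant.

Let $W_i$ realize $\tau(x_i,r_i)$, and let $\zeta\ge0$ be a cut-off function in $Q_{1/2}$ with $\zeta(0)>0$. For a unit vector $e\perp L_0$, the field $X=\zeta\,(z\cdot e)e$ in \eqref{stat} gives
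$$\int\zeta\,|\partial_ew_i|^2\to\frac\Theta2\int_{L_0}\zeta>0,$$
uniformly in $e$. On the other hand, the derivatives of $w_i$ along unit vectors of $W_i$ or of $L_0$ are $O(\beta_i)$ in $L^2(\zeta\,d\xi)$. The angle between $W_i$ and $L_0$ is therefore $O(\beta_i)$. After extraction, $W_i$ is the graph of $\beta_i\ell_i$ with $\ell_i\to\ell$.

Fix $c\in\R^2$, and take orthonormal coordinates $(\tilde y,\tilde z)$, converging to $(y,z)$, in which the graph of $\beta_i(\ell_i+c)$ is $\{\tilde z=0\}$. For any $\zeta\in\mathcal C_c^\infty(Q_{1/2})$ and $b\le k$, the field $X=\zeta|\tilde z|^2\partial_{\tilde y_b}$ gives
$$\Big|\int|\tilde z|^2\,\partial_{\tilde y_b}\zeta\,d\mu_i\Big|\le C\tau(x_i,r_i)\beta_i+Cr_i=o(\beta_i^2).$$
By \eqref{second}, $V+\Theta|h-\ell-c|^2$ is constant. As this holds for every $c$, both $h-\ell$ and $V$ are constant.

Let $\gamma=\lim\beta_i^{-2}\beta(x_i,\theta r_i)^2\in[1,\theta^{-m}]$, after extraction. By (iii), $\gamma\le\frac18+C_0\theta^{-2}V$, so that $\gamma\le2C_0\theta^{-2}V$. Since $\rho(x_i)<\frac14\theta^2r_i$, the last part of (i) gives $\limsup|z_i|\le\theta^2/3$. We can thus apply (iv) with $x_i'=x_i$ and $\sigma=\theta^2$:
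$$\liminf\beta_i^{-2}\beta(x_i,\theta^2r_i)^2\ge c_0\theta^{-4}V\ge\frac{c_0\theta^{-2}}{2C_0}\,\gamma>4\gamma .$$
This is a contradiction.
\fin

We say that a pair $(x,r)$ is \emph{critical} if $\beta(x,r)>\eps_1$ or if $\frac14\theta^2r\le\rho(x)<\frac14r$. For a given $x$, the second condition holds for at most two of the radii $\theta^jR$. By Claim \ref{rare},
\begin{equation}\label{crit}
\sum_{j\ge0}\mu(\mathcal C_j)\le CR^k,\qquad\mathcal C_j=\big\{x\in B_{3R}(a):\ (x,\theta^jR)\hbox{ is critical}\big\}.
\end{equation}

\begin{cl}\label{alt}
There is $\delta\in(0,1)$ with the following property. Assume that $\beta(x,r)\le\delta$, $r\le\delta\beta(x,r)^2$ and $\rho(x)<\frac14\theta r$. Then either $\beta(x,\theta r)\le\frac12\beta(x,r)$, or the set of $x'\in B_r(x)$ such that $(x',\theta^jr)$ is critical for some integer $0\le j\le\delta^{-1}\log(1/\beta(x,r))$ has $\mu$-measure at least $\delta r^k$.
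\end{cl}

\pf We take counterexamples for $\delta=1/i$ and apply Claim \ref{blow}. Since $\beta(x_i,\theta r_i)>\frac12\beta_i$, (iii) shows that $V$ does not vanish identically on $B^k_{1/4}$. By Lebesgue's differentiation theorem, there are a compact set $F\subset B^k_{1/4}$ of positive measure and $v_0,s_0>0$ such that
$$\int_{B^k_s(y)}V\ge v_0s^k\quad\hbox{for all }y\in F\hbox{ and }s\le s_0 .$$
We identify points $x'$ with their coordinates $\xi'$, and choose three constants $A$, $A'$ and $\sigma$, in this order.

For $\xi'\in Q_{1/3}$ and $s\le\theta$, we have $\tau(x',sr_i)^2\le Cs^{-k}\int_{B_{2s}(\xi')}|\nabla_yw_i|^2$. By \eqref{bounds}, \eqref{mono} and Vitali's covering lemma, the points of $Q_{1/3}$ at which
\begin{equation}\label{tilt}
\tau(x',sr_i)\le A\beta_i\quad\hbox{for all }s\le\theta
\end{equation}
fails form a set of $\mu_i$-measure at most $CA^{-2}$. We fix $A\ge1$ with $CA^{-2}\le\frac14\Theta|F|$.

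Next we fix $A'$ such that $\eps_1\theta^{m/2}A'\ge A$ and $\beta(x',\theta r_i)\le A'\beta_i$ on $Q_{1/3}$. The latter holds for large $A'$ by \eqref{bounds}.

Finally, we fix $\sigma=\theta^{j_0}\le s_0$, with $j_0\ge2$ and $v_04^{-k}\sigma^{-2}>A'^2$. Let $U\subset Q_{1/3}$ be the open $\frac\sigma{10}$-neighbourhood of $F\times\{0\}$. We apply (iv) to convergent sequences of points of $\overline U$, and use (i). For large $i$, this gives
$$\beta(x',\sigma r_i)>A'\beta_i\quad\hbox{and}\quad\rho(x')<\tfrac14\sigma r_i\quad\hbox{on }U,\qquad\mu_i(U)\ge\tfrac12\Theta|F| .$$

Let $x'\in U$ satisfy \eqref{tilt}, and write $b_j=\beta(x',\theta^jr_i)$. Since $b_1\le A'\beta_i<b_{j_0}$, there is $1\le j_1<j_0$ with $b_{j_1}\le A'\beta_i<b_{j_1+1}$. Then $b_{j_1}\ge\theta^{m/2}A'\beta_i\ge A\beta_i/\eps_1$. So the conditions
\begin{equation}\label{ind}
b_{j+1}\ge b_j\ge A\beta_i/\eps_1,\qquad\rho(x')<\tfrac14\theta^jr_i
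\end{equation}
hold for $j=j_1$. Suppose that they hold for some $j$ and that $(x',\theta^jr_i)$ is not critical. Then $b_j\le\eps_1$ and $\rho(x')<\frac14\theta^{j+2}r_i$. By \eqref{tilt} and \eqref{seq}, Claim \ref{three} applies for large $i$. It gives $b_{j+2}\ge2b_{j+1}$, and \eqref{ind} holds for $j+1$.

Thus $b_j$ doubles at each step until a critical pair is met. This must happen for some $j\le j_0+2+\log_2(1/\beta_i)$. The points $x'$ for which we have shown this lie in $B_{r_i}(x_i)$ and have $\mu_i$-measure at least $\frac14\Theta|F|$. For large $i$, this contradicts the choice of the sequence.
\fin

{\bf Proof of Theorem \ref{t2}.} By a covering argument we may assume that $R$ is small and work with Euclidean balls. We set $R_j=\theta^jR$.

\step{Step 1: Counting the scales.}
Say that $j\ge1$ is \emph{active} for $x$ if $\rho(x)<\frac14R_j$ and $\beta(x,R_j)>t$. Let $\mathcal A_j(t)$ be the set of $x\in B_{2R}(a)$ for which $j$ is active. We claim that
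\begin{equation}\label{count}
\sum_{j\ge1}\mu\big(\mathcal A_j(t)\big)\le CR^k\log\frac2t .
\end{equation}
Call an active index \emph{slow} if $\beta(x,R_j)>\frac12\beta(x,R_{j-1})$. We follow
$$\Phi_j=\max\big\{0,\log_2(\beta(x,R_j)/t)\big\}$$
as long as $\rho(x)<\frac14R_j$. It starts below $C\log\frac2t$. It increases by at most $C$ at a slow index, decreases by at least $1$ at any other active index, and vanishes at an inactive index. So the number of active indices is at most $C\log\frac2t$ plus $C$ times the number of slow ones.

If $j+1$ is slow for $x$, then $\beta(x,R_j)>\theta^{m/2}t$, and there are three cases.
\begin{itemize}
\item $\beta(x,R_j)>\delta$. By Claim \ref{rare}, the total contribution of these indices is at most $CR^k$.
\item $R_j>\delta\beta(x,R_j)^2$. Then $R_j>\delta\theta^mt^2$, which allows at most $C\log\frac2t$ values of $j$.
\item The second alternative of Claim \ref{alt} holds at $(x,R_j)$. Then
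$$\delta R_j^k\le\sum_{0\le j'\le C\log(2/t)}\mu\big(\mathcal C_{j+j'}\cap B_{R_j}(x)\big).$$
Integrating in $x$ and using $\mu(B_{R_j}(x'))\le CR_j^k$, we see that these points $x$ have measure at most $C\sum_{j'}\mu(\mathcal C_{j+j'})$. By \eqref{crit}, the sum over $j$ is at most $CR^k\log\frac2t$.
\end{itemize}
This proves \eqref{count}.

\step{Step 2: Conclusion.}
The points where $\rho>R_1/50$ contribute at most $CR^k$ to \eqref{log}. For $j\ge1$, let
$$G_j=\big\{x\in B_R(a):\ R_{j+1}<50\rho(x)\le R_j,\ \rho(x)^q|\nabla^qu(x)|>t\big\}.$$
Let $x\in G_j$. By Claim \ref{reg}, $\mu(B_{5\rho(x)}(x))\ge cR_j^k$ and $\beta(x,\rho(x))\ge ct$. Every $x'\in B_{5\rho(x)}(x)$ satisfies $\rho(x')\le11\rho(x)<\frac14R_j$ and $\beta(x',R_j)\ge c\beta(x,\rho(x))$. For some $c'\in(0,1)$ we thus have
$$\mu\big(\mathcal A_j(c't)\cap B_{R_j}(x)\big)\ge cR_j^k .$$
Integrating over $G_j$ with respect to Lebesgue measure, we get
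$$\int_{G_j}\rho^{-2}dx\le CR_j^{-2-k+m}\mu\big(\mathcal A_j(c't)\big)=C\mu\big(\mathcal A_j(c't)\big).$$
Now \eqref{log} follows from \eqref{count}.

By Claim \ref{reg}, $\rho^q|\nabla^qu|$ is bounded. Integrating \eqref{log} against $pt^{p-1}dt$ therefore gives \eqref{Lp}. For $p=2/q$ the powers of $\rho$ cancel. Finally, the singular set is closed and $\HH^{m-1}$-negligible, hence removable for $W^{1,1}$. So $\nabla u\in W^{1,1}(M)$.
\fin

\section{The quantification phenomenon}\label{s2}

We now prove Theorem \ref{t1}. We write $\rho_i$ for the regularity scale of $u_i$, and extract subsequences freely.

\step{Step 1: The concentration set.}
We may assume that $u_i\rightharpoonup u_\infty$ in $H^1$, that $\rho_i\to\rho_\infty$ uniformly and that $|\nabla u_i|_g^2dv_g\rightharpoonup\mu_\infty$. Let $\Sigma=\{\rho_\infty=0\}$. By Claim \ref{reg}, the convergence is smooth away from $\Sigma$. By Claim \ref{reg} and \eqref{mono}, for $a\in\Sigma$ and small $r$,
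$$cr^k\le\mu_\infty(B_g(a,r))\le Cr^k ,$$
and $r^{-k}\mu_\infty(B_g(a,r))$ has a limit as $r\to0$. Hence $\HH^k(\Sigma)<+\infty$ and
$$\mu_\infty=|\nabla u_\infty|_g^2dv_g+\Theta\,\HH^k\llcorner\Sigma,\qquad c\le\Theta\le C .$$
The $k$-density of the first term vanishes $\HH^k$-almost everywhere. By Preiss's theorem \cite{Pre}, a Radon measure in Euclidean space whose $k$-density exists and is positive and finite almost everywhere is $k$-rectifiable. After an isometric embedding of $M$, it follows that $\Sigma$ is rectifiable.

By \eqref{Lp} with $p=q=1$ and Fatou's lemma, $\int_{M\setminus\Sigma}\rho_\infty^{-1}|\nabla u_\infty|\,dv_g<+\infty$. For $x\notin\Sigma$, the above upper bound on $\mu_\infty$ gives
$$\int_\Sigma d_g(a,x)^{1-m}\,d\HH^k(a)\le\frac C{d_g(x,\Sigma)}\le\frac C{\rho_\infty(x)} .$$
So $\int_Md_g(a,x)^{1-m}|\nabla u_\infty(x)|\,dv_g(x)$ is finite for almost every $a\in\Sigma$. By Poincar\'e's inequality, such an $a$ is a Lebesgue point of $u_\infty$.

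\step{Step 2: Choice of a slice.}
We fix a Lebesgue point $a\in\Sigma$ of $u_\infty$ at which $|\nabla u_\infty|^2$ has zero $k$-density and $\Theta\,\HH^k\llcorner\Sigma$ has an approximate tangent plane with multiplicity $\Theta(a)$. If $a\in\partial M$, we also require this plane to be tangent to $\partial M$. Almost every point of $\Sigma$ has these properties.

We take a chart as in Section \ref{s1}, centered and orthonormal at $a$, in which the tangent plane is $L_0$. If $a\in\partial M$, the mirror is $\{z_2=0\}$. Let $D=\overline{\mathbb D}_{1/2}$ if $a\notin\partial M$, and $D=\overline{\mathbb D}_{1/2}\cap\{z_2\ge0\}$ otherwise. If $r_i\to0$ slowly enough, the maps $w_i(\xi)=u_i(r_i\xi)$ satisfy
$$w_i\to u_\infty(a)\hbox{ in }L^1_{loc},\qquad|\nabla w_i|^2d\xi\rightharpoonup\Theta'\,\HH^k\llcorner L_0 .$$
Here $\Theta'=\Theta(a)$ in the interior, and $\Theta'=2\Theta(a)$ on the boundary because of the reflection. Let $\varrho_i(\xi)=\rho_i(r_i\xi)/r_i$. As in Claim \ref{blow}, $\varrho_i\to0$ on $L_0$ and $w_i\to u_\infty(a)$ smoothly away from $L_0$. By \eqref{cacc}, $\int_{Q_2}|\nabla_yw_i|^2\to0$.

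Let $f_i(y)=\int\chi(2|z|)|\nabla w_i|^2dz$. Using $X=\phi(y)\chi(2|z|)\partial_{y_b}$ in \eqref{stat}, we find that $\nabla f_i=\operatorname{div}F_i+F_i'$, with $F_i,F_i'\to0$ in $L^1(B^k_1)$. By Allard's strong constancy lemma \cite{All2}, a sequence of nonnegative functions which is bounded in $L^1$ and has this property is relatively compact in $L^1_{loc}$. Hence $f_i\to\Theta'$ in $L^1_{loc}(B_1^k)$.

We can now choose $y_i\in B^k_{1/2}$ such that the slice $\{y_i\}\times D$ contains no singular point of $w_i$ and
\begin{gather}
\int_D|\nabla w_i(y_i,z)|^2dz\to\Theta(a),\label{sl1}\\
\sup_{0<s\le1/2}s^{-k}\int_{B^k_s(y_i)\times\mathbb D_1}|\nabla_yw_i|^2\to0,\label{sl2}\\
\int_D\varphi_i^{1/2}\varrho_i^{-2}dz\le C,\qquad\hbox{where }\varphi_i=\varrho_i|\nabla w_i| .\label{sl3}
\end{gather}
In \eqref{sl3} and below, functions of $z$ are evaluated at $(y_i,z)$. Indeed, the singular set projects onto a null set of $\R^k$. Conditions \eqref{sl1} and \eqref{sl2} can be met outside sets whose measure tends to $0$, the second by the weak type inequality for the maximal function. Condition \eqref{sl3} holds on half of $B^k_{1/2}$, by \eqref{Lp} with $q=1$ and $p=\frac12$.

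\step{Step 3: Extraction of the bubbles.}
Let $z_i\in D$ satisfy $\liminf\varphi_i(z_i)>0$, and let $\lambda_i=\varrho_i(z_i)$. Since $\nabla w_i\to0$ away from $L_0$, we have $z_i\to0$, and then $\lambda_i\to0$. We set
$$\tilde w_i(\xi)=w_i\big((y_i,z_i)+\lambda_i\xi\big).$$
The rescaled regularity scales converge locally uniformly to a function $\tilde\varrho$ with $\tilde\varrho(0)=1$. By \eqref{sl2}, $\nabla_y\tilde w_i\to0$ in $L^2_{loc}$. By \eqref{stat} and \eqref{mono}, the energy measures thus converge to $\HH^k\otimes\nu$, where $\nu$ is a finite measure on $\R^2$.

By Claim \ref{reg}, $\tilde\varrho(y,z)=0$ if and only if $z$ is an atom of $\nu$, and each atom has mass at least $c$. Let $F$ be the finite set of atoms. Away from $\R^k\times F$, the maps $\tilde w_i$ converge smoothly to a map $\omega(z)$ of finite energy. It is nonconstant because $|\nabla\tilde w_i(0)|=\varphi_i(z_i)$.

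If the rescaled distance to the mirror tends to infinity, or if there is no mirror, $\omega$ is harmonic on the punctured plane. Otherwise we keep only the side corresponding to $M$, and $\omega$ is harmonic with free boundary on a punctured half-plane. Isolated singularities of such maps with finite energy are removable, see \cite{SU} in the interior and \cite{JLZ} on the boundary. This applies to $F$ and to the point at infinity. So $\omega$ is a bubble of $(u_i)$ at $a$. Moreover $E(\omega)\ge c$: otherwise Claim \ref{reg}, applied to $(y,z)\mapsto\omega(z)$ on large flat balls, would show that $\omega$ is constant.

To this bubble we attach the closed regions
$$\Omega_i(R)=\big\{z\in D:\ |z-z_i|\le R\lambda_i,\ \varrho_i(z)\ge\lambda_i/R\big\}.$$
After rescaling, the convergence is smooth on them, and they exhaust the domain of $\omega$ minus $F$ as $R\to+\infty$. Hence
\begin{equation}\label{eb}
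\lim_{R\to+\infty}\limsup_{i\to+\infty}\Big|\int_{\Omega_i(R)}|\nabla w_i|^2dz-E(\omega)\Big|=0 .
\end{equation}

Suppose that we have found $J\ge0$ such sequences $(z_i^j,\lambda_i^j)$, with bubbles $\omega^j$, such that
\begin{equation}\label{sep}
\frac{\lambda_i^j}{\lambda_i^{j'}}+\frac{\lambda_i^{j'}}{\lambda_i^j}+\frac{|z_i^j-z_i^{j'}|}{\lambda_i^j}\to+\infty\quad\hbox{for }j\ne j' .
\end{equation}
On $\Omega_i^j(R)$ we have $\lambda_i^j/R\le\varrho_i\le(2R+1)\lambda_i^j$. For fixed $R$ and large $i$, these regions are therefore pairwise disjoint. By \eqref{sl1} and \eqref{eb}, $cJ\le\Theta(a)$. We define the necks and their size by
$$\mathcal N_i(R)=D\setminus\bigcup_{j=1}^J\Omega_i^j(R),\qquad\delta_i(R)=\sup_{\mathcal N_i(R)}\varphi_i .$$
If $\lim_R\limsup_i\delta_i(R)>0$, there are, along a subsequence, $R_i\to+\infty$ and $z_i\in\mathcal N_i(R_i)$ with $\liminf\varphi_i(z_i)>0$. This gives one more sequence satisfying \eqref{sep}. The process stops after at most $\Theta(a)/c$ steps, and then
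\begin{equation}\label{small}
\lim_{R\to+\infty}\limsup_{i\to+\infty}\delta_i(R)=0 .
\end{equation}

\step{Step 4: The necks carry neither energy nor length.}
By \eqref{sl3},
$$\int_{\mathcal N_i(R)}|\nabla w_i|^2dz=\int_{\mathcal N_i(R)}\varphi_i^2\varrho_i^{-2}dz\le C\delta_i(R)^{3/2}.$$
Together with \eqref{sl1}, \eqref{eb} and \eqref{small}, this proves that $\Theta(a)=\sum_jE(\omega^j)$.

Let $z\in\mathcal N_i(R)$. For $\alpha\in(0,\pi)$, we follow the ray from $z$ with angle $\alpha$ until it first meets some $\Omega_i^j(R)$ or the circle $\partial\mathbb D_{1/2}$. This segment stays in $D$. The mean over $\alpha$ of the length of its image is at most
$$\frac1\pi\int_{\mathcal N_i(R)}\frac{\varphi_i(z')}{\varrho_i(z')\,|z-z'|}\,dz' .$$
By \eqref{sl3}, the part where $|z-z'|\ge\frac14\varrho_i(z')$ is at most $C\delta_i(R)^{1/2}$. On the remaining part, $\varrho_i(z')$ is comparable to $\varrho_i(z)$ and $|z-z'|\le\frac12\varrho_i(z)$, so its contribution is at most $C\delta_i(R)$. Thus $w_i(y_i,z)$ lies within $C\delta_i(R)^{1/2}$ of a value taken on some $\Omega_i^j(R)$ or on $\partial\mathbb D_{1/2}$.

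Let $\Gamma$ be the union of $\{u_\infty(a)\}$ and of the images of the bubbles. It is compact. For fixed $R$, the values of $w_i$ on the $\Omega_i^j(R)$ and on $\partial\mathbb D_{1/2}$ approach $\Gamma$ uniformly. By \eqref{small}, so do all the values of $w_i$ on the slice. Conversely, each point of $\Gamma$ is a limit of such values. Hence the connected sets $w_i(\{y_i\}\times D)$ converge to $\Gamma$ in the Hausdorff distance, and $\Gamma$ is connected. This completes the proof of Theorem \ref{t1}.
\fin

{\bf Proof of Corollary \ref{c1}.} We regard $\mathbb B^{n+1}$ as a subset of a large flat torus $N$, with $K=\mathbb S^n$. The components of $u_i$ are bounded harmonic functions. So $\Sigma\subset\partial M$, and no bubble is a sphere. A harmonic disc with free boundary in the ball is conformal. If nonconstant, it covers an equatorial disc by \cite{FS}, and its energy belongs to $2\pi\mathbb N$; see also \cite{LP,MS}. The corollary follows from Theorem \ref{t1}.
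\fin

\end{document}
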